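\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\X}{\mathbf X}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Schnyder woods, the twenty-vertex model, and SLE$_1$}
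\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the triangular lattice, Schnyder woods are the configurations of Baxter's twenty-vertex model. Li, Sun and Watson conjectured that the uniform measure on them is described in the scaling limit by imaginary geometry with $\kappa=1$. We prove that a flow line of this model in a simply connected domain converges to SLE$_1(\rho)$, in the sense of Loewner driving functions. In particular its scaling limit is conformally invariant. The proof uses an observable which satisfies half of the Cauchy--Riemann equations. We recover the other half from a positivity property of two independent copies of the model.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{3-orientation} of a planar triangulation is an orientation in which every inner vertex has three outgoing edges. A \emph{flow line} is a directed path that always takes the middle one of the three. The flow lines form three spanning trees, called a \textbf{Schnyder wood} \cite{Schnyder}. On the triangular lattice there are $\binom63=20$ possibilities at each vertex, and the uniform measure on 3-orientations is the \textbf{twenty-vertex model}, whose entropy was computed by Baxter \cite{Baxter}.

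Li, Sun and Watson \cite{LiSW} studied Schnyder woods when the triangulation is also random. They proved that the three trees converge, in the mating-of-trees sense, to three $\SLE_{16}$ curves on a Liouville quantum gravity surface. The branches of the limiting trees are the flow lines of imaginary geometry \cite{MS} with $\kappa=1$, which are $\SLE_1$-type curves. In \cite[Section 1.6]{LiSW} they conjectured that imaginary geometry with $\kappa=1$ also governs the fixed triangular lattice, where no encoding by random walks is available.

In this article we prove that a flow line of the twenty-vertex model converges to $\SLE_1(\rho)$ (Theorem~\ref{thm:main}). The main step is Theorem~\ref{thm:iso}, which shows that a certain lattice observable is asymptotically holomorphic.

\subsection{Wooded domains}

Let $\TT$ be the triangular lattice with unit edges. A \textbf{domain} is a bounded simply connected open set $\Omega$ whose boundary is a union of edges of $\TT$. We treat boundary points as prime ends, so that $\Omega$ is a triangulated disk with a simple boundary cycle. Vertices and edges not on this cycle are \emph{inner}. By Euler's formula, a triangulated disk with $p$ inner vertices and $m$ boundary vertices has
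\begin{equation}\label{eq:euler}
3p+m-3\quad\text{inner edges.}
\end{equation}
We call $\Omega$ \textbf{$(K,n)$-tame} if its diameter is at most $n$ and the direction of its boundary, lifted along the boundary cycle, oscillates by at most $K\log n$.

A \textbf{marked domain} has a distinguished boundary vertex $a$ and five boundary edges $x_1,\dots,x_5$. These are pairwise disjoint and appear in this counterclockwise order.

\begin{definition}
A \textbf{wood} on a marked domain is an orientation of its inner edges such that
\begin{enumerate}
\item $a$ and all inner vertices have out-degree $3$;
\item on each marked edge, one endpoint has out-degree $0$ and the other has out-degree $1$;
\item all remaining boundary vertices have out-degree $1$.
\end{enumerate}
Its \textbf{flow line} $\gamma$ starts along the middle outgoing edge of $a$, leaves one outgoing edge on each side at every inner vertex, and stops on reaching the boundary.
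\end{definition}

These are the boundary conditions that flow lines themselves create. Out-degree $1$ says that the boundary is a flow line, and out-degree $0$ makes a corner. A triangle bounded by flow lines has three corners, and a flow line entering it creates two more. Each marked edge is a corner whose position is left free by one lattice step.

\subsection{SLE$_1$ as the scaling limit}

Let $J=\{1,2,4,5\}$. Given $V^4_0<V^5_0<0<V^1_0<V^2_0$ and a standard Brownian motion $B$, let
\begin{equation}\label{eq:sde}
dW_t=dB_t+\sum_{k\in J}\frac{dt}{V^k_t-W_t},\qquad dV^k_t=\frac{2\,dt}{V^k_t-W_t},\qquad W_0=0,
\end{equation}
up to the first time $\tau$ at which $W$ meets some $V^k$. The Loewner equation $\partial_tg_t=2/(g_t-W_t)$ then generates $\SLE_1(-1,-1,-1,-1)$ in the upper half plane $\HH$. This is a flow line of a Gaussian free field with $\kappa=1$ \cite{MS}. The point $\infty$ acts as a fifth force point of weight $-1$, since the five weights add up to $\kappa-6$.

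\begin{theorem}\label{thm:main}
Let $\Omega_\delta$ be marked domains in $\delta\TT$, each carrying at least one wood, such that $\delta^{-1}\Omega_\delta$ is $(K,K/\delta)$-tame for a fixed $K$. Let $\Phi_\delta:\Omega_\delta\to\HH$ be conformal maps sending $a$ to $0$ and the midpoint of $x_3$ to $\infty$. Suppose that, as $\delta\to0$, the maps $\Phi_\delta^{-1}$ converge locally uniformly to a conformal map and $\Phi_\delta(x_k)\to V^k_0$ for $k\in J$.

Let $\gamma_\delta$ be the flow line of a uniform wood on $\Omega_\delta$, and let $W^\delta$ be the driving function of $\Phi_\delta(\gamma_\delta)$. Then $W^\delta$ can be coupled with the solution of \eqref{eq:sde} so that $W^\delta\to W$ in probability, locally uniformly on $[0,\tau)$.
\end{theorem}

No regularity of the limiting domain is needed. If the five marked points approach a common point slowly enough, a diagonal argument gives ordinary chordal $\SLE_1$.

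\begin{remark}
Woods exist whenever no inner edge joins two boundary vertices and no path of at most three inner edges separates $a$ from two of the marked edges. This follows from \eqref{eq:euler} and Hakimi's criterion, recalled in Section~\ref{sec:spiral}, and is not used below.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} establishes the conjecture of \cite{LiSW} for one flow line, in the topology of driving functions. We do not prove convergence in the uniform topology on curves, or convergence of the three Peano curves to $\SLE_{16}$.
\end{remark}

\subsection{Relation to other models and works}

\subsubsection*{Six-vertex model}
Kenyon, Miller, Sheffield and Wilson \cite{KMSW} predicted SLE limits for analogous curves in the six-vertex model. The height function of that model on the square lattice is now known to converge to the Gaussian free field in a wide range of parameters \cite{DKLM,OpenAI}; see also \cite{ADHLM}. Those results concern a different lattice, and we do not use them. Delocalization of height functions on cubic planar graphs, such as the dual of $\TT$, was studied by Lammers \cite{Lammers}.

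\subsubsection*{Parafermionic observables}
Our observable is a conserved current of the kind produced by quantum group symmetry \cite{BF,IWWZ}. Such currents satisfy only half of the discrete Cauchy--Riemann equations, which is a well-known obstacle in Smirnov's program \cite{Smirnov}. Once the observable is known to converge, we identify the curve by the martingale method of Lawler, Schramm and Werner \cite{LSW}.

\subsubsection*{Two copies and zeros}
Exchanging two height functions inside a level contour of their difference is Sheffield's cluster swap \cite{Sheffield}. The positivity in Lemma~\ref{lem:pos} is a relative of the spin and percolation representations of the six-vertex model \cite{Lis,GL}, applied here to the difference of two copies. Propagating information through a zero-free region goes back to Yang and Lee \cite{YL}. Our observable sits on the edge of the zero-free region that we obtain, and Lemma~\ref{lem:edge} is what allows us to reach it.

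\subsection{Outline}

In Section~\ref{sec:obs} we define the observable. It counts orientations with one extra outgoing edge, weighted by $e^{sh}$, where $h$ is the height at the exceptional vertex and $s=i\pi/2$. In Section~\ref{sec:two} we show that such sums do not vanish for $|\im s|\le\pi/2$, and that the primitive of the observable has bounded distortion. Section~\ref{sec:heights} deduces logarithmic estimates for the heights. In Section~\ref{sec:iso} we prove local rotation invariance for small $s$ and continue it to $s=i\pi/2$. This supplies the missing equation. In Section~\ref{sec:sle} we identify the limit of the observable and prove Theorem~\ref{thm:main}.

\section{Schnyder woods and a conserved current}\label{sec:obs}

Until Section~\ref{sec:sle} the mesh is $1$. Faces are identified with their centers, and two faces are adjacent if they share an inner edge. A \emph{boundary face} is a face with a boundary edge. We write $i^x=e^{i\pi x/2}$. The letters $c$ and $C$ denote positive constants, as do the constants implicit in $\lesssim$ and $\asymp$. They are absolute, apart from dependence on parameters that a statement declares fixed.

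\subsection{Heights and labels}

A \textbf{profile} is a function $d$ from the vertices of $\Omega$ to $\{0,1,3\}$ which equals $3$ at inner vertices, differs from $1$ at no more than seven boundary vertices, and satisfies $\sum_{u\in\partial\Omega}(1-d(u))=4$. By \eqref{eq:euler}, its sum is one less than the number of inner edges. For a vertex $v$, let $\cC(v)$ be the set of orientations of the inner edges with out-degrees $d+\1_v$. We call $v$ the \textbf{vortex}, and put
\[
Z(v)=|\cC(v)|,\qquad Z_\partial=\sum_{u\in\partial\Omega}Z(u).
\]

The \textbf{height function} of $\sigma\in\cC(v)$ is defined on faces by
\begin{equation}\label{eq:height}
h_\sigma(f')-h_\sigma(f)=\pm\tfrac12-\tfrac1{2\pi}\Delta_{ff'}\arg(\cdot-v)
\end{equation}
for adjacent $f,f'$. The sign is $+$ when $f'$ is to the left of the common edge, and $\Delta_{ff'}$ denotes the increment along the segment from $f$ to $f'$. These increments sum to zero around every inner vertex. To fix the constant, choose a \emph{base} boundary edge, with midpoint $b$ and face $f_b$. Take a branch of $\arg(b-v)$ continuous in $v\in\Omega$, continue it along the segment from $b$ to $f_b$, and set $h_\sigma(f_b)=-\frac1{2\pi}\arg(f_b-v)$.

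If $v$ is on the boundary, then $H_\sigma=h_\sigma+\frac1{2\pi}\arg(\cdot-v)$ is single valued and has increments $\pm\frac12$. Move counterclockwise along the boundary faces, past a vertex $w$ at which the boundary turns left by $\beta$. Then $H_\sigma$ changes by
\begin{equation}\label{eq:turn}
1-\operatorname{outdeg}(w)-\tfrac{3}{2\pi}\beta .
\end{equation}
The same count on one side of a flow line shows that $H_\sigma+\frac3{2\pi}(\text{lifted direction})$ is constant along it. For any $v$, the heights of the boundary faces are the same for all $\sigma\in\cC(v)$.

For a face $f$ at the vortex, define the \textbf{label}
\[
L_\sigma(v,f)=h_\sigma(f)+\tfrac2\pi\arg(f-v)\in\R/4\Z .
\]
All labels lie in one coset of $\Z$.

\begin{lemma}\label{lem:labels}
Let $f'$ follow $f$ counterclockwise around $v$, across the inner edge $e=vu$.
\begin{enumerate}
\item $L_\sigma(v,f')-L_\sigma(v,f)$ is $1$ if $e$ leaves $v$, and $0$ otherwise.
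\item Suppose that $e$ leaves $v$, and let $\sigma^*\in\cC(u)$ be obtained by reversing it. Then $h_{\sigma^*}(g)=h_\sigma(g)-\frac1{2\pi}\Delta_{vu}\arg(g-\cdot)$ for every face $g$. If $L_\sigma(v,f)=\ell$, then $L_{\sigma^*}(u,f)=\ell-1$ and $L_{\sigma^*}(u,f')=\ell+2$.
\item If $ww'$ is a boundary edge with face $g$, then the label $L(w,g)$ on $\cC(w)$ and the label $L(w',g)$ on $\cC(w')$ are determined by the profile, and they differ by $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the difference is $\pm\frac12-\frac16+\frac23$. In (2), the two sides of the first formula have the same increments and the same normalization. The labels follow because $e$ subtends the angle $-2\pi/3$ at $f$ and $2\pi/3$ at $f'$.

For (3), let $\Omega$ lie to the left of $ww'$ and write $L=H+\frac3{2\pi}\arg$. By \eqref{eq:turn}, $H(g)$ is larger by $1$ when the vortex is at $w'$ than when it is at $w$, and the argument is larger by $2\pi/3$. This applies to every boundary edge except the base edge. For that edge the claim follows from the others, because $\sum(1-d)=4$. The computation defines these labels even when $\cC(w)$ or $\cC(w')$ is empty.
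\end{proof}

Give each outgoing edge of the vortex the label of the face preceding it. An \textbf{$\ell$-move} reverses the edge labeled $\ell$, if there is one. By Lemma~\ref{lem:labels}, its inverse is an $(\ell+2)$-move.

\begin{lemma}\label{lem:slide}
Let $v$ be inner and $\sigma\in\cC(v)$. Repeated $\ell$-moves carry the vortex along a simple flow line of $\sigma$ to the boundary. The resulting map $\cC(v)\to\bigsqcup_{u\in\partial\Omega}\cC(u)$ is injective. In particular $Z(v)\le Z_\partial$.
\end{lemma}

\begin{proof}
An inner vortex has one outgoing edge of each label, and the edges labeled $\ell$ and $\ell+2$ have one outgoing edge between them on each side. So the vortex follows a flow line. Suppose it closed a cycle of length $m$ around $p$ vertices. All but one vertex of the cycle would send an edge inside, so there would be at least $3p+m-1$ edges inside, contradicting \eqref{eq:euler}. The inverse moves retrace the path, which gives injectivity.
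\end{proof}

\subsection{From the observable to a polygon}

The \textbf{observable} is
\[
\Psi(v,f)=\sum_{\sigma\in\cC(v)}i^{L_\sigma(v,f)},\qquad f\text{ a face at }v.
\]

\begin{proposition}\label{prop:F}
There is a function $F$ on vertices and faces with $F(f)-F(v)=\Psi(v,f)$. If $ww'$ is a counterclockwise boundary edge with face $g$, then
\[
F(g)-F(w)=Z(w)\,\omega,\qquad F(w')-F(g)=Z(w')\,\omega
\]
for a unit vector $\omega$. At each boundary vertex $w$, the direction $\omega$ turns left by $(1-d(w))\pi/2$.
\end{proposition}

\begin{proof}
We must check that $\Psi(v,f')-\Psi(v,f)=\Psi(u,f')-\Psi(u,f)$ for each inner edge $vu$. Only orientations in which this edge leaves the vortex contribute. Pair them as in Lemma~\ref{lem:labels}(2). A pair contributes $i^{\ell+1}-i^\ell$ to the left side and $i^{\ell+2}-i^{\ell-1}$ to the right side, and these are equal. The boundary statements follow from parts (1) and (3) of that lemma, with $\omega=i^{L(w,g)}$.
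\end{proof}

At the midpoint $m$ of a boundary edge with face $g$, set $F(m)=F(g)$. Extend $F$ linearly to the triangles $(v,f,f')$ and $(w,g,m)$. The union of the triangles at $v$ is the \textbf{cell} of $v$. Then $F$ is continuous, and it maps $\partial\Omega$ to a rectilinear polygon of perimeter $2Z_\partial$.

\section{Two independent copies}\label{sec:two}

A \textbf{problem} consists of a domain, an inner vortex $v$ or no vortex, a set of \emph{fixed} faces, and values on the fixed faces. All boundary faces must be fixed, and each fixed face must be joined to a boundary face through fixed faces. A \emph{solution} is a function $h$ with these values that satisfies \eqref{eq:height} for some choice of signs. The last term of \eqref{eq:height} is omitted if there is no vortex. We only consider problems that have a solution. Thus $\cC(v)$ is the solution set of a problem, through $h_\sigma$ if $v$ is inner and through $H_\sigma$ otherwise.

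The minimum of two solutions with integer difference again satisfies \eqref{eq:height}. We also use the standard fact that raising the fixed values by integers raises the uniform solution stochastically \cite{Holley,Sheffield}.

Two problems $P,P'$ are \textbf{adjacent} if they differ only in their values, and each value of $P$ exceeds that of $P'$ by $0$ or $1$. We allow $P=P'$. For solutions $h$ of $P$ and $h'$ of $P'$, write
\[
D=h-h',\qquad S=h+h'.
\]
The increments of $D$ lie in $\{0,\pm1\}$. The function $S$ determines which edges have the same orientation in both copies, and what that orientation is.

\subsection{Islands}

Let $O^+$ be the set of faces joined to a fixed face by a path on which $D\le0$. Define $O^-$ in the same way with $D\ge0$. A face in $O^+\cap O^-$ is \textbf{exposed}, and it has $D=0$. An \textbf{island} is a component of the set of faces that are not exposed.

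For $\eps=\pm1$, an \emph{$\eps$-hole} is a component of the complement of $O^\eps$. On the faces of an $\eps$-hole that are fixed or adjacent to its complement, $D=\eps$. Its other faces form its \emph{core}.

\begin{lemma}\label{lem:island}
The islands are exactly the $\eps$-holes that meet $O^{-\eps}$, for $\eps=\pm1$. If the pair of solutions is changed on the core of an island, it remains an island with the same sign.
\end{lemma}

\begin{proof}
Let $N$ be a $(-1)$-hole. It contains no fixed face, and each face outside it is joined to a boundary face by a path avoiding it. So $N$ is bounded by a simple cycle of inner edges. Along this cycle $D=-1$ on the inner side and $D=0$ on the outer side.

Let $f,f'$ be the inner faces of two consecutive edges of the cycle, which meet at $u$. We claim that they are joined within $\{D\le0\}$. This is clear unless the sector of $N$ at $u$ contains a face with $D\ge1$. In that case the sector has at least five faces, with values $-1,0,1,0,-1$. Since $u$ lies on at most six faces, only one face is left at $u$. It is the outer face of both edges, and it joins $f$ to $f'$.

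Hence all faces along the cycle, on both sides, lie in one component of $\{D\le0\}$. If this component is not in $O^+$, then $N$ misses $O^+$ and lies in a $(+1)$-hole. If it is in $O^+$, then each $(+1)$-hole either lies inside $N$, or is disjoint from $N$ and not adjacent to it. So the islands are the maximal holes. An $\eps$-hole fails to be maximal exactly when it misses $O^{-\eps}$.

A change on the core of an $\eps$-hole does not affect $O^\eps$. Nor does it affect a path witnessing that the hole meets $O^{-\eps}$, since we may stop that path when it first enters the hole.
\end{proof}

The \textbf{reflection} in an island of sign $\eps$ replaces $(h,h')$ by $(h'+\eps,h-\eps)$ on the island. It changes only the core, so it is an involution. It preserves $S$, and on the island it sends $D$ to $2\eps-D$.

When $P=P'$, islands also give a recursion. Fix an island of sign $+1$ and the values of the pair off its core. On the island, $(h,h'+1)$ is then an arbitrary pair of solutions of a single problem $Q$, in which all faces off the core are fixed. This problem has fewer free faces than $P$. Exchanging $h$ and $h'$ matches these data with those of an island of sign $-1$, with the same $Q$.

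\begin{lemma}\label{lem:pos}
Let $P,P'$ be adjacent, let $f$ be a face, and let $g\ge0$ be a function of $S$. Summing over pairs of solutions,
\begin{equation}\label{eq:pos1}
\sum g(S)\cos\big(\tfrac\pi2D(f)\big)=\sum g(S)\,\1\{f\text{ is exposed}\}.
\end{equation}
If $P=P'$ and $|\theta|\le\pi/2$, then
\begin{equation}\label{eq:pos2}
\sum g(S)\cos(\theta D(f))\ge\sum g(S)\,\1\{f\text{ is exposed}\}.
\end{equation}
\end{lemma}

\begin{proof}
Reflection in the island containing $f$ changes the sign of $\cos(\frac\pi2D(f))$, which proves \eqref{eq:pos1}. For \eqref{eq:pos2}, two matched islands containing $f$ contribute $2\cos\theta$ times a sum of the same form for $Q$. That sum is nonnegative by induction on the number of free faces.
\end{proof}

\subsection{Zeros and comparison}

For a problem with $Z$ solutions, put
\[
T_f(s)=\sum_he^{sh(f)},\qquad \varphi_f=|T_f(i\pi/2)|/Z .
\]
Primes refer to a second problem.

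\begin{proposition}\label{prop:zeros}
\leavevmode
\begin{enumerate}
\item $T_f$ has no zeros in $|\im s|\le\pi/2$. Up to a constant, $h(f)$ has the law of a sum of independent $\{0,1,2\}$-valued variables. Moreover,
\[
\Var h(f)\le2\log(1/\varphi_f),\qquad |T_f(i\theta)|\ge Z\varphi_f^{\theta^2}\quad(|\theta|\le1).
\]
For each $t>0$, $\arg T_f$ varies by at most $C(t)\log(1/\varphi_f)$ on the segment $[-t,t]+i\pi/2$.
\item For adjacent problems, $T_f\ol{T'_f}$ lies in the closed first quadrant when $\im s=\pi/2$.
\item Let $\Lambda$ be a connected set of faces. Let $G$ be a function of pairs of solutions of adjacent problems, with $|G|\le1$, which changes sign under reflection in any island containing $\Lambda$. Then $|\sum G|\le ZZ'\sum_{f\in\Lambda}\varphi_f\varphi_f'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Apply \eqref{eq:pos2} with $g=e^{(\re s)S(f)}$. The pairs with $h=h'$ show that $|T_f(s)|^2>0$. Up to a power of $z=e^s$, the function $T_f$ is therefore a real polynomial whose zeros lie in the left half plane. It splits into linear and quadratic factors with nonnegative coefficients.

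Consider a factor with variance $V$ and characteristic function $\phi$. Then $|\phi(\pi/2)|^2\le1-V$, and $|\phi(\theta)|^2\ge1-\theta^2V\ge(1-V)^{\theta^2}$ for $|\theta|\le1$. The argument of the factor varies by at most $2\pi$ on the segment. When $V\le c(t)$ it varies by $O(e^{2t}V)$, since all but $O(V)$ of the mass is then at one value. Combining the factors proves (1).

(2) Apply \eqref{eq:pos1} to $(h,h')$ for the real part, and to $(h'+1,h)$ for the imaginary part.

(3) The pairs for which $\Lambda$ lies in an island cancel. In every other pair some $f\in\Lambda$ is exposed. By \eqref{eq:pos1}, the number of pairs with $f$ exposed is $\re(T_f\ol{T'_f})(i\pi/2)$.
\end{proof}

\subsection{The shape of a cell}

The \emph{state} of a vertex $v$ is its set $I$ of outgoing inner edges. Let $\hat h$ be the average of $h$ over the faces at $v$. The \textbf{local vector} $\X(s)$ has coordinates
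\[
\X_I(s)=\sum_{h\text{ with state }I}e^{s\hat h}.
\]
For a face $f$ at $v$, the difference $h(f)-\hat h$ is a bounded function of the state. The event that both copies have state $I$ is determined by $S$, so we may apply \eqref{eq:pos2} to its complement. This gives $|\X_I|\lesssim|T_f|$, and hence
\begin{equation}\label{eq:XT}
\|\X(s)\|\asymp|T_f(s)|\qquad\text{for }|\re s|\le1,\ |\im s|\le\pi/2 .
\end{equation}
For the problem $\cC(v)$, put $\rho(v)=\|\X(i\pi/2)\|$. Note that $\rho(v)\le Z(v)$.

\begin{proposition}\label{prop:cell}
For every face $f$ at $v$ we have $|\Psi(v,f)|\asymp\rho(v)$. If $\Psi,\Psi'$ are the values on counterclockwise consecutive faces at $v$, then
\begin{equation}\label{eq:cell}
\im(\Psi'\ol\Psi)\ge2^{-1/2}\,|\Psi'-\Psi|\,\max(|\Psi|,|\Psi'|).
\end{equation}
Furthermore $|\Psi'-\Psi|\gtrsim\rho(v)$ across some inner edge at $v$, unless $\rho(v)=0$, and $\Psi'\ne\Psi$ across each edge that leaves $v$ in some orientation in $\cC(v)$. All of this remains true, with the same constants, if orientations are weighted by $e^{th(f_0)}$ for a face $f_0$ and a real $t$.
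\end{proposition}

\begin{proof}
The first claim is \eqref{eq:XT}. Let $e$ separate $f$ from $f'$. Write $\Psi=\beta+\beta'$, where $\beta$ collects the orientations in which $e$ leaves $v$. Then $\Psi'-\Psi=(i-1)\beta$. By \eqref{eq:pos1}, $|\beta|^2$ counts the pairs in which $e$ leaves $v$ in both copies and $f$ is exposed. So $|\beta|\ge|\X_I(i\pi/2)|$ whenever $e\in I$, which gives the two lower bounds.

Next, $\beta\ol{\beta'}$ is the sum of $i^{D(f)}$ over the pairs with $D(f')=D(f)+1$. By symmetry between the copies, it equals $n_0-in_1$, where
\[
n_0=\tfrac12\sum_{D(f')\ne D(f)}\cos\big(\tfrac\pi2D(f)\big),\qquad n_1=\tfrac12\sum_{D(f')\ne D(f)}\cos\big(\tfrac\pi2D(f')\big).
\]
Both are nonnegative by \eqref{eq:pos1}. Therefore $\im(\Psi'\ol\Psi)=|\beta|^2+n_0+n_1\ge|\beta|(|\beta|+|\beta'|)$, which implies \eqref{eq:cell}. The weights only multiply $g$ by $e^{tS(f_0)}$.
\end{proof}

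Thus $F$ has nonnegative Jacobian. On the cell of $v$, its Dirichlet energy and the area of its image, counted with multiplicity, are both $\asymp\rho(v)^2$. The number of preimages of a generic point is the winding number of the boundary polygon around that point.

\section{Height estimates}\label{sec:heights}

We first study $F$ in a rhombus. From it we deduce an upper bound on heights in general domains, and a lower bound on their fluctuations at the vortex.

\subsection{A spiral in the rhombus}\label{sec:spiral}

Let $R_n$ be the lattice rhombus of side $n$, with profile $0$ at its four corners and $1$ at its other boundary vertices. Its boundary heights are $O(1)$, by \eqref{eq:turn}.

Hakimi's criterion \cite{Hakimi} states that a graph has an orientation with out-degrees $d$ if and only if $\sum d$ is the number of edges and every vertex set $B$ meets at least $\sum_Bd$ edges. In $R_n$, the number of inner edges meeting $B$, minus $\sum_Bd$, is half the sum of two numbers: the number of inner edges with exactly one endpoint in $B$, and the number of obtuse corners in $B$. This integer is positive whenever $B$ meets an inner edge. So the criterion holds for the inner edges with any one edge $e$ removed. Hence $e$ can leave a vortex at either of its endpoints. By Proposition~\ref{prop:cell}, $F$ has positive Jacobian on every triangle $(v,f,f')$.

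\begin{proposition}\label{prop:spiral}
Let $f_0$ be a face of $R_n$ at distance at least $n/10$ from the boundary.
\begin{enumerate}
\item Some adjacent faces $f,f'$ within distance $C\log n$ of $f_0$ satisfy $|F(f)-F(f')|\ge n^{-C}Z_\partial$.
\item Let $v_0$ be a vertex of $f_0$ and let $T=T_{f_0}$ for the problem $\cC(v_0)$. For $t\ge1$ and $n\ge n_0(t)$,
\[
\arg T(t+i\pi/2)-\arg T(-t+i\pi/2)\ge(ct-C)\log n ,
\]
with the argument continued along the segment. Here $c$ and $C$ do not depend on $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a map with a dilation.} Fix a real $t$. Let $v$ range over the universal cover of $R_n\setminus\{f_0\}$, and give $\sigma\in\cC(v)$ the weight
\[
\exp\big(t\,[h_\sigma(f_0)+\tfrac1{2\pi}\arg(f_0-v)]\big).
\]
By Lemma~\ref{lem:labels}(2), moves preserve this weight. So Proposition~\ref{prop:F} gives a map $F^t$ on the cover, with $F^t(f_0)=0$, which is multiplied by $e^t$ under one turn around $f_0$. We restrict it to the union of the triangles $(v,f,f')$, where it is open and preserves orientation. One turn of the boundary is mapped to four segments, each turning left by $\pi/2$ from the previous one.

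The map $F^t$ vanishes only at $f_0$. Indeed, a generic real linear function of $F^t$ increases on two consecutive sides and decreases on the other two, so it changes sign at most twice per turn. Hence the total variation of $\arg F^t$ along the boundary is at most $2\pi$. By the argument principle, the change of $\arg F^t$ is the sum of the angles of the image at all zeros, including zeros on the boundary. The zero $f_0$ alone contributes at least $2\pi$.

Write $\log F^t=\lambda+i\vartheta$, with the branch continuous in $t$. We have just seen that $\vartheta$ is monotone along the boundary. This has two consequences. First, on each side $\vartheta$ is within $\pi/2$ of the outward normal direction, so $\vartheta=O(1)$ on one turn of the boundary, uniformly in $t$. Second, $\log F^t$ has degree one, and so is injective, as a map to the cylinder $\C/(t+2\pi i)\Z$. The function $y=2\pi\lambda-t\vartheta$ is single valued and tends to $-\infty$ at $f_0$. The part $\{y_1\le y\le y_2\}$ of the cylinder has area $y_2-y_1$. Finally,
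\begin{equation}\label{eq:center}
\vartheta(v_0)=\arg T(t+i\pi/2)+\text{const}.
\end{equation}

\emph{Step 2: cells.} For an inner vertex $v$ not on $f_0$, let $A(v)$ and $b(v)$ be the area and the diameter of the image of its cell under $\log F^t$. Then
\begin{equation}\label{eq:ab}
b(v)\lesssim A(v)+\sqrt{A(v)} .
\end{equation}
To see this, write $\rho=\rho(v)$ for the weighted model. By Proposition~\ref{prop:cell}, the image of the cell under $F^t$ is a polygon of diameter $\asymp\rho$, and the lines through its sides are at distance $\gtrsim\rho$ from $F^t(v)$. So it is star-shaped with respect to a disk of radius $c\rho$. Let $r$ be its distance from $0$. If $r\ge\rho$, then $b\lesssim\rho/r\asymp\sqrt A$. If $r<\rho$, then $b\lesssim1+\log(\rho/r)$, while the cone from the nearest point over the disk gives $A\gtrsim1+\log(\rho/r)$. Note also that $\vartheta$ varies by $O(1)$ on each cell.

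\emph{Step 3: an annulus.} Let $M$ be a large absolute constant. Let $U_j$ be the annulus of vertices at graph distance at least $jM$ from both $v_0$ and the boundary, and let $\cA_j=\sum_{v\in U_j}A(v)$. Along the circuit at distance $r$ from $v_0$, the function $\log F^t$ changes by $t+2\pi i$. So \eqref{eq:ab} and Cauchy--Schwarz show that this circuit carries area $\gtrsim(1+t^2)/r$ once $r\ge1+|t|$. Summing over $\sqrt n\le r\le n/20$ gives
\begin{equation}\label{eq:Alow}
\cA_j\ge c(1+t^2)\log n\qquad\text{for }jM\le\sqrt n .
\end{equation}
On the other hand, the side lengths and areas of all image triangles in one turn lie between $e^{-C(t)n^2}$ and $e^{C(t)n^2}$. By injectivity, $\cA_1\le n^3$ for large $n$. So there is $1\le j\le C\log n$ with $\cA_j\le(1+1/M)\cA_{j+1}$. Put $\cA=\cA_j$.

Let $p$ and $q$ be any points on the outer and inner boundaries of the union of the cells of $U_j$. Join them by a random path of cells of $U_j$, winding at most once, which visits $v$ with probability $\lesssim1/(1+\operatorname{dist}(v,\{p,q\}))$. A polygonal path with uniformly perturbed intermediate points has this property. These probabilities are $\lesssim1/M$ on $U_{j+1}$, and their squares sum to $O(\log n)$. The cells of $U_j\setminus U_{j+1}$ carry area at most $\cA/M$. Averaging \eqref{eq:ab} over the path gives, for $M$ large enough,
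\begin{equation}\label{eq:pq}
|\log F^t(p)-\log F^t(q)|\le C\cA/M+C\sqrt{\cA\log n}\le\cA/(4\pi)+C\log n .
\end{equation}
By injectivity, $y$ takes its maximum over the annulus at an outer point $p$ and its minimum at an inner point $q$, and $\cA\le y(p)-y(q)$. Combining this with \eqref{eq:pq},
\begin{equation}\label{eq:twist}
t\,(\vartheta(q)-\vartheta(p))\ge\cA/2-C\log n .
\end{equation}

\emph{Step 4: conclusion.} The points $p$ and $q$ are within $C\log n$ cells of the boundary and of $v_0$ respectively. So $\vartheta(p)=O(\log n)$ and $\vartheta(q)=\vartheta(v_0)+O(\log n)$. Now \eqref{eq:center}, \eqref{eq:Alow} and \eqref{eq:twist}, applied to $t$ and to $-t$, give (2).

For (1), take $t=0$. Then $\cA\le C\log n$ by \eqref{eq:twist}, so \eqref{eq:pq} gives $|F(q)|\ge n^{-C}|F(p)|$ for all outer $p$ and inner $q$. The image of $F$ is a rectangle of perimeter $2Z_\partial$ containing $0$. So $|F|\ge Z_\partial/4$ on one of its sides, and $\sum_v\rho(v)^2\lesssim Z_\partial^2$. There are $cn$ disjoint paths of length $C\log n$ from this side to the annulus, and on one of them $\sum\rho(v)=o(Z_\partial)$. Thus $|F(p)|\ge Z_\partial/5$ for some $p$. Since $F(f_0)=0$, some cell between $f_0$ and $q$ has $\rho(v)\ge n^{-C}Z_\partial$. Proposition~\ref{prop:cell} finishes the proof.
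\end{proof}

\subsection{Upper bounds on heights}

\begin{proposition}\label{prop:tails}
For all $K,B$ there is $K'$ with the following property. Consider a problem without a vortex on a domain of diameter at most $n$, in which only the boundary faces are fixed and the values are at most $K\log n$ in absolute value. Then its uniform solution satisfies $\max|H|\le K'\log n$ with probability at least $1-n^{-B}$.
\end{proposition}

\begin{proof}
We begin with the rhombus $R_{10n}$. For a boundary vertex $x$ with $Z(x)>0$, let $\mu_x$ be the uniform measure on $\cC(x)$. By \eqref{eq:turn}, any two of these problems are adjacent, in one order or the other. Each has mean height $O(1)$ everywhere, by monotonicity and the symmetry $H\mapsto-H$.

Let $f_0$ be at distance at least $n$ from the boundary, and let $e=vu$ be the edge between the faces given by Proposition~\ref{prop:spiral}(1). With $\beta$ as in the proof of Proposition~\ref{prop:cell}, there is a label $\ell$ with $\re(i^{-\ell}\beta)\ge n^{-C}Z_\partial$. This real part is the number of $\ell$-moves from $v$ to $u$ minus the number from $u$ to $v$.

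By Lemma~\ref{lem:slide}, the $\ell$-moves partition $\bigsqcup_w\cC(w)$ into finite chains. The chains start at the orientations with no edge labeled $\ell+2$ and end at those with no edge labeled $\ell$. Labels at a boundary vortex are deterministic, so the set of starting orientations and the set of ending orientations are both unions of entire sets $\cC(x)$ with $x$ on the boundary. The net number of moves across $e$ telescopes along each chain. Hence there are $x,x'$ such that
\[
|\mu_x(e\text{ leaves }v)-\mu_{x'}(e\text{ leaves }v)|\ge n^{-C}.
\]
Apply Proposition~\ref{prop:zeros}(3) to the two faces of $e$, with $G$ the difference of the two indicators. It gives $\varphi_f\ge n^{-C}$ under $\mu_x$ for one of these faces. By Proposition~\ref{prop:zeros}(1) and Bernstein's inequality, $|H(f)|\le C(B)\log n$ with $\mu_x$-probability at least $1-n^{-B-5}$. By monotonicity and the Lipschitz property of $H$, the same holds for $H(f_0)$ under one fixed measure $\mu=\mu_{x_0}$, for every such $f_0$.

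Now place the given domain at the center of $R_{10n}$. With $\mu$-probability at least $\frac12$, the heights on its boundary faces are at most $C\log n$ in absolute value. On this event, the conditional law of $\mu$ inside the domain, raised by $(K+C)\log n+O(1)$, dominates the given problem. The corresponding lower bound holds too. A union bound over the faces completes the proof.
\end{proof}

\begin{proposition}\label{prop:vortextails}
For all $K,A$ there is $K'$ with the following property. Let $\Omega$ be $(K,n)$-tame, let $R\subset\Omega$ be a lattice rhombus, and let $v$ be an inner vertex with $Z(v)\ge n^{-A}Z_\partial$. Then for all but a fraction $1/n$ of $\sigma\in\cC(v)$, the oscillation of $h_\sigma$ on $R$ is at most $K'\log n$.
\end{proposition}

\begin{proof}
Move the vortex along a flow line $\eta$ to the boundary as in Lemma~\ref{lem:slide}, and call the result $\sigma^*$. By \eqref{eq:turn} and tameness, Proposition~\ref{prop:tails} applies to each $\cC(x)$ with $x$ on the boundary. Take $B=A+1$. By injectivity, $\max|H_{\sigma^*}|\le C\log n$ for all but a fraction $1/n$ of $\sigma$. The reversal of $\eta$ is a flow line of $\sigma^*$, so the lifted direction of $\eta$ then oscillates by at most $C\log n$.

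For a simple path, the oscillation of $\arg(\eta-f)$ exceeds that of its direction by at most $2\pi$. Indeed, consider the image under $\log(\cdot-f)$ of the part of $\eta$ between a minimum and a maximum of this argument. It is a simple arc crossing a horizontal strip, so its total turning is at most $2\pi$ in absolute value. Its direction is that of $\eta$ minus $\arg(\eta-f)$.

Lemma~\ref{lem:labels}(2) now gives $|h_\sigma-h_{\sigma^*}|\le C\log n$. Finally, $h_{\sigma^*}-H_{\sigma^*}$ oscillates by $O(1)$ on the convex set $R$.
\end{proof}

\subsection{Delocalization at the vortex}

Let $m$ be even and let $v$ be the center of $R_m$. Consider problems on $R_m$ with vortex $v$ in which only the boundary faces are fixed. Let $\xi_0$ be the boundary values of $\cC(v)$. If $\xi$ has oscillation at most $K\log m$, then after subtracting a constant, $\xi-\xi_0$ is integer valued and bounded by an integer $k=K\log m+O(1)$. The values
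\begin{equation}\label{eq:chain}
\xi_j=\min(\xi,\xi_0+j),\qquad -k\le j\le k,
\end{equation}
form a chain of adjacent problems from $\xi_0-k$ to $\xi$. Each has oscillation $O(k)$.

\begin{proposition}\label{prop:deloc}
For each $K$ there is $c>0$ such that, for large $m$, any $\xi$ as above has $\varphi_f\le m^{-c}$ for the faces $f$ at $v$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:zeros}(2), the increment of $\arg T_f$ along $[-t,t]+i\pi/2$ changes by at most $\pi/2$ at each step of the chain. By Proposition~\ref{prop:spiral}(2), this increment for $\xi$ is at least $(ct-C)\log m-\pi k$. For a large enough $t=t(K)$ it exceeds $\log m$. By Proposition~\ref{prop:zeros}(1), it is at most $C(t)\log(1/\varphi_f)$.
\end{proof}

\section{Isotropy of the observable}\label{sec:iso}

In this section we prove that $F$ maps a cell in the bulk to an almost regular hexagon.

\begin{theorem}\label{thm:iso}
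Fix $K,A,r>0$. Let $\Omega$ be a $(K,n)$-tame domain with a profile. Let $v$ be a vertex at distance at least $rn$ from the boundary, with $\rho(v)\ge n^{-A}Z_\partial>0$. Then for counterclockwise consecutive faces $f,f'$ at $v$,
\[
\Psi(v,f')=(e^{i\pi/3}+o(1))\,\Psi(v,f),
\]
where $o(1)\to0$ uniformly as $n\to\infty$.
\end{theorem}

Let $\X(s)$ be the local vector of $\cC(v)$. Let $\varrho$ be the permutation of states given by rotation through $\pi/3$. Since $\rho(v)\le Z(v)\le Z_\partial$, the hypothesis gives
\begin{equation}\label{eq:hyp}
Z(v)\ge n^{-A}Z_\partial,\qquad \rho(v)\ge n^{-A}Z(v).
\end{equation}
We measure the distance between two complex lines by the Hilbert--Schmidt distance between their orthogonal projections. For the lines through $Y$ and $Y'$, it is comparable to $\|Y\wedge Y'\|/(\|Y\|\|Y'\|)$. Let $\Pi(\theta)$ be the projection on $\X(i\theta)$, and let $e(\theta)$ be the distance between the lines through $\X(i\theta)$ and $\varrho\X(i\theta)$.

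\begin{lemma}\label{lem:small}
For $0\le\theta\le\pi/2$ we have $e(\theta)\le Cn^{-c(\pi/2-\theta)}$.
\end{lemma}

\begin{proof}
Let $R_m\subset\Omega$ be centered at $v$, with $m\asymp n$. For boundary values $\xi$ on $R_m$, write $\X^\xi$ and $Z^\xi$ for the local vector and the number of solutions. Call $\xi$ \emph{good} if its oscillation is at most $K'\log n$, with $K'$ from Proposition~\ref{prop:vortextails}.

Suppose first that $|\theta|\le\frac12$. For adjacent $\xi,\xi'$, a coordinate of $\X^\xi(i\theta)\wedge\X^{\xi'}(i\theta)$ is the sum over pairs of
\[
e^{i\theta(\hat h+\hat h')}\big(\1\{\text{states }I,I'\}-\1\{\text{states }I',I\}\big).
\]
Reflection in an island containing the six faces at $v$ exchanges the two states and preserves $\hat h+\hat h'$. By \eqref{eq:XT}, the six numbers $\varphi_f$ are comparable; let $\varphi$ be one of them. Proposition~\ref{prop:zeros}(3) gives $\|\X^\xi\wedge\X^{\xi'}\|\lesssim Z^\xi Z^{\xi'}\varphi\varphi'$, and Proposition~\ref{prop:zeros}(1) gives $\|\X^\xi(i\theta)\|\gtrsim Z^\xi\varphi^{1/4}$. So the two lines are at distance $\lesssim(\varphi\varphi')^{3/4}$. Sum this along the chain \eqref{eq:chain} and use Proposition~\ref{prop:deloc}. For every good $\xi$, the line through $\X^\xi(i\theta)$ is then within $Cn^{-c}$ of the line through $\X^{\xi_0}(i\theta)$.

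Now $\X=\sum_\xi w(\xi)\X^\xi$, where $w(\xi)$ counts the extensions of $\xi$ outside $R_m$, and $\sum_\xi w(\xi)Z^\xi=Z(v)$. By Proposition~\ref{prop:vortextails}, the vector $\X(i\theta)$ is within $Cn^{-c}Z(v)$ of the line through $\X^{\xi_0}(i\theta)$. By \eqref{eq:hyp} and Proposition~\ref{prop:zeros}(1), its norm is $\gtrsim n^{-A\theta^2}Z(v)$. So there is $\theta_0>0$ such that the two lines are within $Cn^{-c}$ for $|\theta|\le\theta_0$.

The domain rotated through $\pi/3$ about $v$ satisfies the same hypotheses, and its local vector is a multiple of $\varrho\X$. Comparing both domains with the same rhombus gives $e(\theta)\le Cn^{-c}$ for $|\theta|\le\theta_0$.

Finally, by \eqref{eq:XT}, the function $(\X\wedge\varrho\X)/T_f^2$ is holomorphic and uniformly bounded on the rectangle $|\re s|\le1$, $|\im s|\le\pi/2$. Its norm at $i\theta$ is comparable to $e(\theta)$. The harmonic measure of the segment $i[-\theta_0,\theta_0]$ in this rectangle, seen from $i\theta$, is $\gtrsim\pi/2-\theta$. The two-constants theorem completes the proof.
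\end{proof}

Lemma~\ref{lem:small} says nothing once $\pi/2-\theta$ is of order $1/\log n$. The next lemma covers this last stretch.

\begin{lemma}\label{lem:edge}
If $\cos\theta=\eta\in(0,\frac12]$ and $\theta\in(0,\pi/2)$, then
\[
\|\Pi(\theta)-\Pi(\pi/2)\|\lesssim\eta+\sqrt{\frac{\eta\log n}{\log(1/\eta)}} .
\]
\end{lemma}

\begin{proof}
For a problem $Q$ with vortex $v$, consider the matrix $A_Q(\theta)=\X^Q(i\theta)\X^Q(i\theta)^*$. It is the sum, over pairs of solutions with states $I,I'$, of $e^{i\theta(\hat h-\hat h')}$ times the matrix unit $E_{II'}$. Let $U_Q(\theta)$ be the part of this sum in which some face at $v$ is exposed. In all other pairs the six faces lie in one island. The recursion described before Lemma~\ref{lem:pos} gives
\[
A_Q(\theta)=U_Q(\theta)+2\cos\theta\sum_{Q'}w(Q,Q')A_{Q'}(\theta),
\]
with weights $w\ge0$ independent of $\theta$. Write $q=\cos\theta$ and iterate, starting from $\cC(v)$. We obtain a finite sum
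\begin{equation}\label{eq:expand}
\X(i\theta)\X(i\theta)^*=\sum_{N\ge0}\sum_Qq^Nw_N(Q)\,U_Q(\theta),\qquad w_N\ge0,
\end{equation}
whose only term with $N=0$ is that of $\cC(v)$ itself.

At $\theta=\pi/2$ the recursion gives $U_Q=A_Q=t_Q\Pi_Q$, where $t_Q=\|\X^Q(i\pi/2)\|^2$ and $\Pi_Q$ is a projection of rank one. The trace of $U_Q(\theta)$ equals $t_Q$ for every $\theta$, because equal states and one exposed face force $D=0$ on all six faces. By \eqref{eq:pos1} and \eqref{eq:XT}, the number of pairs counted in $U_Q$ is $\lesssim t_Q$. Each of them has $\hat h-\hat h'=O(1)$. Hence
\begin{equation}\label{eq:U}
U_Q(\theta)=t_Q\big(\Pi_Q+O(q)\big).
\end{equation}

Let $\E_q$ be expectation for the law on pairs $(N,Q)$ proportional to $q^Nw_N(Q)t_Q$. Its normalizing constant is $G(q)=\|\X(i\theta)\|^2$. Put $m(q)=\E_q\Pi_Q$. Then $m(0)=\Pi(\pi/2)$, and by \eqref{eq:expand} and \eqref{eq:U},
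\[
m(q)=\Pi(\theta)+O(q).
\]
Since $\Pi(\theta)$ and all the $\Pi_Q$ have norm one, it follows that
\[
\E_q\|\Pi_Q-m(q)\|^2=1-\|m(q)\|^2\lesssim q .
\]
We have $m'(q)=q^{-1}\Cov_q(N,\Pi_Q)$ and $\frac d{dq}\E_qN=q^{-1}\Var_qN$. So Cauchy--Schwarz gives $\|m'(q)\|\lesssim(\frac d{dq}\E_qN)^{1/2}$. Applying it again,
\[
\|m(\eta)-m(0)\|\lesssim\sqrt{\eta\,\E_\eta N}.
\]
By Jensen's inequality and \eqref{eq:hyp},
\[
\eta^{-\E_\eta N}\le\frac{G(1)}{G(\eta)}\le\frac{Z(v)^2}{\rho(v)^2}\le n^{2A}.
\]
Thus $\E_\eta N\le2A\log n/\log(1/\eta)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Take $\eta=\sqrt{\log\log n}/\log n$. Then the bounds in Lemmas~\ref{lem:small} and~\ref{lem:edge} both tend to $0$, so $e(\pi/2)\to0$. Hence any limit of $\X(i\pi/2)/\rho(v)$ is an eigenvector of $\varrho$. Each $\Psi(v,f)$ is $e^{i\arg(f-v)}$ times a linear function of $\X(i\pi/2)$, and these six linear functions are rotations of one another. So in the limit, consecutive values of $\Psi$ have a constant ratio $\zeta$, which is a sixth root of unity. By Proposition~\ref{prop:cell}, $\zeta\ne1$ and $\im\zeta\ge|\zeta-1|/\sqrt2$. The only possibility is $\zeta=e^{i\pi/3}$.
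\end{proof}

\section{Convergence to SLE$_1$}\label{sec:sle}

We now return to marked domains in $\delta\TT$. We choose the base edge between $x_3$ and $x_4$.

\subsection{Scaling limit of the observable}

Fix $j\in\{2,3\}$. Consider a profile which equals $3$ at $a$, equals $0$ at both endpoints of $x_j$ and at one endpoint of every other marked edge, and equals $1$ elsewhere on the boundary. There are sixteen such profiles. By Proposition~\ref{prop:F}, the boundary polygon turns by $-\pi$ at $a$ and by $\pi/2$ at each of the six zeros of the profile. The image of $x_j$ is a side of length $Z^*$, the sum of $Z$ over the two endpoints of $x_j$. The two sides adjacent to it, which we call \emph{long}, are antiparallel. Summed over the sixteen profiles, $Z^*$ is exactly the number of woods.

In a half plane coordinate where $a$, $x_3$ and $x_k$ ($k\in J$) are at $W$, $\infty$ and $V^k$, put
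\begin{align*}
\psi_3(w)&=(w-W)\prod_{k\in J}(w-V^k)^{-1/2},\\
\psi_2(w)&=\frac{w-W}{(V^2-W)(w-V^2)}\prod_{k\in J\setminus\{2\}}\frac{|V^2-V^k|^{1/2}}{(w-V^k)^{1/2}} .
\end{align*}
The primitive of $\psi_j$ is a Schwarz--Christoffel map. It has the same angles as our polygon, and it has an infinite strip of width $\pi$ at $x_j$.

\begin{proposition}\label{prop:conv}
Let $\Omega_\delta$ be marked domains that are tame as in Theorem~\ref{thm:main}, with profiles as above. Let $\Phi_\delta:\Omega_\delta\to\HH$ send the midpoint of $x_3$ to $\infty$. Suppose that $\Phi_\delta^{-1}$ converges locally uniformly to a conformal map $\Phi^{-1}:\HH\to\Omega$, and that the marked points converge to distinct points. Then for $\chi\in C_c^\infty(\Omega)$,
\[
\int\chi\,\partial F=Z^*\Big(\omega_j\int\chi\,(\psi_j\circ\Phi)\,\Phi'+o(1)\Big).
\]
Here $|\omega_j|=1/\pi$, and $\omega_j$ depends only on $j$ and on the direction of the image of the base edge.
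\end{proposition}

\begin{proof}
We argue along subsequences. Let $R$ be the total length of the sides that are not long. If $R=0$, the polygon has winding number zero everywhere, so $F$ is constant and there is nothing to prove. Otherwise divide $F$ by $R$, so that now $R=1$. Normalize by $F(a)=0$, and rotate so that the long side arriving at $x_j$ points to the right. Let $f_\delta$ be $F$ transported to the unit disk by $\Phi_\delta$ and a fixed M\"obius map.

\emph{Step 1: compactness.} The polygon lies in the half strip $\{\re\ge-1,\ |\im|\le1\}$ and has bounded winding number. So $F$ takes its values in this half strip, with bounded multiplicity. By Proposition~\ref{prop:cell}, $\rho(v)\lesssim1$ for all $v$, and the Dirichlet energy of $f_\delta$ on $\{\re f_\delta\le T\}$ is $\lesssim T$ for $T\ge1$. Also $\re f_\delta\le1$ on a boundary arc of length bounded below. Sobolev's inequality for the truncations of $\re f_\delta$ shows that $\{\re f_\delta>T\}$ has area $O(T^{-q})$ for every $q$. By H\"older's inequality on dyadic ranges of $T$, the maps $f_\delta$ are bounded in $W^{1,3/2}$. Let $f$ be a weak limit. The boundary traces converge in $L^1$.

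There are $O(\delta^{-2})$ boundary vertices, so $Z_\partial\lesssim\delta^{-2}$ in our normalization. On a compact subset of $\Omega$, Theorem~\ref{thm:iso} therefore gives $|\bar\partial F|=o(|\partial F|)$ on every cell with $\rho(v)\ge\delta^4$. On the other cells $|\nabla F|\lesssim\delta^3$. Hence $f$ is holomorphic.

\emph{Step 2: $f$ is not constant.} Suppose that it is. Away from $a$ and $x_j$, the boundary curve is locally monotone in some direction, with increments comparable to its length. So convergence of the traces forces the length of the image of each compact arc avoiding $a$ and $x_j$ to tend to $0$. The long sides lie on horizontal lines at distance $Z^*$, so $Z^*\to0$ as well.

It remains to consider a neighborhood of $a$. By Fubini's theorem and the one-dimensional Sobolev embedding, there is a small circular crosscut around $a$ on which $f_\delta$ converges uniformly along a subsequence. The boundary of the region that it cuts off is mapped to the image of the crosscut, together with a segment traversed back and forth. The winding number of this curve vanishes outside the convex hull of the image of the crosscut. So each cell in the region with $\rho(v)>0$ is mapped into that hull, whose diameter tends to $0$. By Beurling's estimate, boundary cells have uniformly small diameter in the disk. So the image of a neighborhood of $a$ in the boundary has length tending to $0$. This contradicts $R=1$.

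\emph{Step 3: identification.} Transport $f$ to $\HH$. On each arc between marked points, its trace moves monotonically along a line with the prescribed direction. By reflection, a constant unimodular multiple of $f'/\psi_j$ extends holomorphically to the sphere minus the marked points, and is nonnegative on the real line. Since $f'$ is in $L^{3/2}$ in the disk coordinate, the singularities are at worst poles. By nonnegativity they have even order.

A pole at one of the five marked edges would make $f'$ grow at least like the power $-5/2$ of the distance, contradicting $f'\in L^{3/2}$. A pole at $a$ would make the trace unbounded near $a$, where it is bounded by $1$. So $f'=\omega\psi_j$ for a constant $\omega\ne0$, whose argument is fixed by the direction of the side containing the base edge. The distance between the long sides is $\pi|\omega|$, so $Z^*/R\to\pi|\omega|>0$. The proposition follows.
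\end{proof}

\subsection{From the observable to the driving function}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Omega_{\delta,k}$ be $\Omega_\delta$ slit along the first $k$ steps of the flow line, with the tip in place of $a$. Let $t_k$ be the capacity time of this slit, and let $g_t$ be the Loewner maps of $\Phi_\delta(\gamma_\delta)$. In this proof $W$ denotes $W^\delta$, and $V^k_t$ is the image of $\Phi_\delta(x_k)$ under $g_t$.

Fix $T$ and $\eps>0$. We stop at the first step at which the time exceeds $T$, or $W$ is within $\eps$ of some $V^k$, or the lifted direction of the flow line has changed by more than $K'\log(1/\delta)$. Apply Proposition~\ref{prop:tails} to each choice of the five vertices of out-degree $0$, and recall the relation between heights and direction after \eqref{eq:turn}. For large $K'$, the third alternative has probability tending to $0$. Up to the stopping step the slit domains are tame, with a larger constant. By Beurling's estimate, a single step changes $t$ and $W$ by $o(1)$, uniformly. Choose $\chi\ge0$, not identically zero, supported in a small disk whose image in $\HH$ lies above height $3\sqrt T$. The curve stays away from this disk.

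\emph{Two martingales.} Consider a wood on $\Omega_{\delta,k}$, or an orientation in $\cC(v)$ with $v$ near the support of $\chi$. The middle outgoing edge of the tip ends at an inner vertex. Otherwise this edge, which is small in the half plane coordinate, would cut off a triangulated disk containing no marked edge and no vortex. All but one of the boundary vertices of that disk would send an edge inside it, contradicting \eqref{eq:euler}.

The orientations with a given middle edge are exactly the corresponding orientations of the domain slit along that edge, and their heights and labels are unchanged. So the number of woods and the numbers $\Psi(v,f)$ are both additive over the possible next steps. For $j\in\{2,3\}$, let $M^j_k$ be the sum of $\int\chi\,\partial F$ over the sixteen profiles of $\Omega_{\delta,k}$, divided by the number of woods. The numerator is a fixed linear combination of the numbers $\Psi(v,f)$. By Proposition~\ref{prop:conv}, for small $\delta$ it vanishes for any next step that admits no wood. Hence $M^j$ is a martingale up to the stopping step.

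The maps $\Phi_\delta^{-1}\circ g_t^{-1}$ form a normal family whose limits are conformal, and the marked points stay apart. So Proposition~\ref{prop:conv} holds uniformly before stopping:
\begin{equation}\label{eq:mart}
M^j_k=\omega_j\int\chi\,(Y^j_{t_k}\circ\Phi_\delta)\,\Phi_\delta'+o(1),\qquad Y^j_t(z)=\psi_j(g_t(z))\,g_t'(z),
\end{equation}
where $\psi_j$ is formed with the current values of $W$ and the $V^k$.

\emph{Expansion.} Put $u=g_t(z)-W$, $y_k=V^k-W$, $y=y_2$, and $b=\sum_{k\in J}1/y_k$. Write $Y^3=Au$ and $Y^2=Bu/y$. Loewner's equation gives
\[
\partial_t\log A=-\frac2{u^2}+\frac bu,\qquad
\partial_t\log B=-\frac2{u^2}+\frac bu+\frac1{uy}-\frac by+\frac1{y^2}.
\]
Consider a time interval of length $\Delta t=O(\eta^2)$ on which $W$ oscillates by $O(\eta)$. Taylor's formula gives
\begin{align*}
\Delta Y^3&=-A\,(\Delta W-b\,\Delta t)+O(\eta^3),\\
\Delta Y^2&=B\,(g_t(z)-V^2)\Big[\frac{\Delta W-b\,\Delta t}{y^2}+\frac{(\Delta W)^2-\Delta t}{y^3}\Big]+O(\eta^3),
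\end{align*}
with the coefficients evaluated at the start of the interval. If the support of $\chi$ is small enough, the integrals in \eqref{eq:mart} of $A$ and of $B(g_t-V^2)$ are bounded away from $0$.

Divide the curve into blocks, ending a block at the first step at which $|\Delta W|\ge\eta$ or $\Delta t\ge\eta^2$, or at the stopping step. For $\delta$ small in terms of $\eta$, optional stopping and \eqref{eq:mart} give, conditionally on the past at the start of each block,
\[
\E[\Delta W-b\,\Delta t]=O(\eta^3),\qquad \E[(\Delta W)^2-\Delta t]=O(\eta^3).
\]
Every block except the last has $(\Delta W)^2+\Delta t\ge\eta^2$, so the expected number of blocks is $O(\eta^{-2})$. Thus, up to errors of expected size $O(\eta)$, the process $W_t-\int_0^tb$ is a martingale with increments $O(\eta)$ whose conditional variances add up to the elapsed time. Let $\delta\to0$ and then $\eta\to0$. By the martingale central limit theorem \cite[Section 7.1]{EK}, this process converges to a stopped standard Brownian motion. Before stopping, the coefficients of \eqref{eq:sde} are Lipschitz, so $W^\delta$ converges to its stopped solution. Letting $\eps\to0$ and $T\to\infty$ completes the proof.
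\end{proof}

\end{document}
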